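\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{ddd}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\KK}{\mathrm{KK}_{\mathrm{sep}}}
\newcommand{\KKG}{\mathrm{KK}^{G}_{\mathrm{sep}}}
\newcommand{\kk}{\mathrm{kk}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\cN}{\mathcal{N}}

\title{Nuclear models for $K$-nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a separable $C^*$-algebra is $K$-nuclear in the sense of Skandalis if and only if it is $KK$-equivalent to a nuclear $C^*$-algebra. More generally, for every countable group $G$ we determine which objects of the equivariant Kasparov category are represented by amenable actions on nuclear $C^*$-algebras, or equivalently on Kirchberg algebras. The proof is phrased in terms of $KK$-theory as a stable $\infty$-category obtained by localizing the category of $C^*$-algebras. It follows that every algebra with a Spanier--Whitehead dual has a nuclear model. We also show that Germain's conjecture on the $KK$-theory of amalgamated free products is false.
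\end{abstract}

\tableofcontents

\section{Introduction and statements}

\subsection{$K$-nuclear $C^*$-algebras}

Let $A$ and $B$ be separable $C^*$-algebras. An $(A,B)$-bimodule is a Hilbert $B$-module $E$ together with a homomorphism $\pi\colon A\to L(E)$. Vectors $\xi_1,\dots,\xi_r$ in $E$ give rise to a completely positive \emph{coefficient map}
\[
A\to M_r(B)\,,\qquad a\mapsto \big(\langle \xi_i,\pi(a)\xi_j\rangle\big)_{i,j}\,.
\]
A completely positive map is nuclear if it is a point-norm limit of compositions of two completely positive maps through matrix algebras. The bimodule is called nuclear if all its coefficient maps are nuclear.

\begin{ddd}[Skandalis \cite{Sk88}]
The algebra $A$ is $K$-nuclear if the identity in $KK(A,A)$ is represented by a Kasparov cycle whose bimodule is nuclear.
\end{ddd}

This notion is modelled on Cuntz's $K$-amenability \cite{Cu83}. Skandalis showed that a $K$-nuclear algebra $A$ has the main $K$-theoretic features of a nuclear one: the functor $KK(A,-)$ is half-exact, and $A\otimes_{\max}B\to A\otimes_{\min}B$ is a $KK$-equivalence. Every algebra which is $KK$-equivalent to a nuclear algebra is $K$-nuclear. Using this he proved that $C^*_r(\Gamma)$ is not $KK$-equivalent to any nuclear algebra if $\Gamma$ is a cocompact lattice in $Sp(n,1)$ with $n\ge2$.

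These results leave the question whether, conversely, every $K$-nuclear algebra is $KK$-equivalent to a nuclear one. To our knowledge it has remained open. Our first theorem answers it.

\begin{theorem}\label{thm:A}
A separable $C^*$-algebra is $K$-nuclear if and only if it is $KK$-equivalent to a separable nuclear $C^*$-algebra.
\end{theorem}

In particular, the universal coefficient theorem holds for all separable nuclear algebras if and only if it holds for all $K$-nuclear algebras. Theorem \ref{thm:A} is the case of the trivial group in Theorem \ref{thm:main} below.

\begin{rem}
For exact algebras, Kirchberg's existence theorem (see \cite{Ga24}) turns nuclear cycles into nuclear homomorphisms with purely infinite targets. This suggests an approach through ordinary inductive limits. That route is closed in general, since the domain of a nuclear monomorphism is exact, while a $K$-nuclear algebra need not be. An example is $C^*(F_2)$.
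\end{rem}

\subsection{The equivariant theorem}

Let $G$ be a countable group. By a $G$-algebra we mean a separable $C^*$-algebra with a $G$-action. The symbol $\rtimes$ denotes the maximal crossed product, and cpc stands for completely positive and contractive. We put
\[
SA:=C_0((0,1),A)\,,\qquad \ell:=\ell^2(\nat)\otimes\ell^2(G)\,,\qquad \mathbb{K}_G:=K(\ell)\,.
\]

We work in the $\infty$-category $\KKG$ of Bunke, Engel and Land \cite{BEL}, the Dwyer--Kan localization of the category of $G$-algebras at the $KK^G$-equivalences. We write $\kk^G$ for the localization functor, and we omit $G$ if it is trivial. We use the following facts from \cite[Thms.~1.3, 1.4, 1.22 and Prop.~1.7]{BEL}.
\begin{enumerate}
\item $\KKG$ is stable and has countable colimits. Its homotopy category is the triangulated Kasparov category of \cite{MN06}.
\item $\kk^G$ is homotopy invariant and stable under tensoring with the compact operators on a non-zero separable $G$-Hilbert space. It preserves countable sums, and it sends extensions with an equivariant cpc split to fibre sequences.
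\item Both tensor products and both crossed products descend to $\KKG$.
\end{enumerate}

\begin{ddd}\mbox{}
\begin{enumerate}
\item A $G$-algebra $N$, an equivariant completely positive map $\varphi$, or an equivariant bimodule $E$ is called $G$-nuclear if $N\rtimes G$, $\varphi\rtimes G$, or $E\rtimes G$, respectively, is nuclear.
\item A $G$-algebra $A$ is called $K_G$-nuclear if the identity in $KK^G(A,A)$ is represented by a cycle with a $G$-nuclear bimodule.
\item We let $\cN^G$ be the full subcategory of $\KKG$ of objects equivalent to $\kk^G(N)$ for some $G$-nuclear $G$-algebra $N$.
\end{enumerate}
\end{ddd}

By \cite[Thm.~4.5]{AD87}, a $G$-algebra is $G$-nuclear if and only if it is nuclear and the action is amenable. (The term has a different meaning in \cite{BEL}.) The next definition connects cycles with algebras.

\begin{ddd}\label{def:hn}
A $G$-algebra $A$ is $G$-nuclear up to homotopy if for every compact subset $F$ of $A$ and every $\epsilon>0$ there is an equivariant cpc map $\Phi\colon A\to C([0,1],A)$ such that:
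\begin{enumerate}
\item $\ev_0\circ\Phi=\id_A$.
\item $\ev_1\circ\Phi$ is $G$-nuclear.
\item $\|\Phi(ab)-\Phi(a)\Phi(b)\|\le\epsilon$ for all $a,b$ in $F$.
\end{enumerate}
\end{ddd}

\begin{theorem}\label{thm:main}
For a $G$-algebra $A$ the following assertions are equivalent.
\begin{enumerate}
\item\label{m1} $A$ is $K_G$-nuclear.
\item\label{m2} $S(A\otimes\mathbb{K}_G)$ is $G$-nuclear up to homotopy.
\item\label{m3} $\kk^G(A)$ belongs to $\cN^G$.
\item\label{m4} $A$ is $KK^G$-equivalent to a Kirchberg algebra with an amenable action.
\end{enumerate}
\end{theorem}

The proof will be completed in Section \ref{sec:model}. The passage from \ref{m3} to \ref{m4} is due to Ozawa and Suzuki \cite{OS21}, and for the trivial group to Kirchberg. The new part is that \ref{m1} implies \ref{m3}. Gabe and Szab\'o \cite{GS24} classify amenable outer actions on stable Kirchberg algebras by their $KK^G$-equivalence classes. Theorem \ref{thm:main} says in terms of Kasparov cycles which classes contain an amenable action on a Kirchberg algebra.

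\begin{rem}
We explain the method and its sources. One can construct a morphism as a zig-zag of homomorphisms whose backward arrows are semisplit and have contractible kernels, without writing down a cycle. (Similarly, in \cite{BEL} the localization is computed from a category of fibrant objects whose fibrations are the semisplit surjections.) For an algebra $A$ which is $G$-nuclear up to homotopy we concatenate infinitely many of the homotopies $\Phi$. This produces a diagram
\[
A\xleftarrow{\ \simeq\ }Z\longrightarrow Y\longrightarrow A\,,\qquad Y\xrightarrow{\ \simeq\ }N\,,
\]
in which $N$ is $G$-nuclear and the zig-zag represents the identity. Countable colimits in $\KKG$ then turn the retract $A$ of $N$ into a $G$-nuclear algebra. Once the formal properties above are granted, these deductions can also be read in the homotopy category.

The algebra $N$ is a generalized inductive limit in the sense of Blackadar and Kirchberg \cite{BK97}. Infinite concatenations of homotopies are familiar from shape theory \cite{Da94}, see also \cite{BD24}. The maps $\Phi$ come from a completely positive form of the Connes--Higson construction \cite{CH90}, \cite{HLT99}.
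\end{rem}

\subsection{$K$-amenable groups and dualizable objects}

Ozawa and Suzuki \cite{OS21} obtained Assertion \ref{k3} of the next corollary for groups with the Haagerup property, using the Higson--Kasparov theorem. We determine all groups for which it holds.

\begin{kor}\label{cor:Kam}
The following assertions are equivalent.
\begin{enumerate}
\item\label{k1} $G$ is $K$-amenable.
\item\label{k2} $\kk^G(\C)$ belongs to $\cN^G$.
\item\label{k3} Every $G$-action on a separable nuclear $C^*$-algebra is $KK^G$-equivalent to an amenable action on a Kirchberg algebra.
\end{enumerate}
\end{kor}

Spanier--Whitehead duality has also been studied for non-nuclear algebras, for instance for reduced group algebras in \cite{NP20}. Up to equivalence, these give no additional examples.

\begin{kor}\label{cor:dual}
If $\kk(A)$ is dualizable in $\KK$ for $\otimes_{\min}$ or for $\otimes_{\max}$, then $A$ is $KK$-equivalent to a Kirchberg algebra.
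\end{kor}

Both corollaries will be shown in Section \ref{sec:cor}.

\subsection{Amalgamated free products}

We consider a commutative square of separable $C^*$-algebras
\begin{equation}\label{eq:square}
\begin{array}{ccc}
D&\longrightarrow&A\\
\downarrow&&\downarrow\\
B&\longrightarrow&P\rlap{\,.}
\end{array}
\end{equation}
Assume for the moment that $D$ is a subalgebra of $A$ and of $B$, and that $P=A*_DB$ is the full amalgamated free product. Cuntz \cite{Cu82} conjectured that the square gives a Mayer--Vietoris sequence in $K$-theory. Germain \cite{Ge97} conjectured more precisely that a canonical homomorphism, recalled in \eqref{eq:j}, is a $KK$-equivalence. This means that $\kk$ sends \eqref{eq:square} to a pushout square. It is known for instance if $D$ is finite-dimensional \cite{Th03}, and whenever there are conditional expectations onto $D$ \cite{FG20}.

\begin{theorem}\label{thm:square}
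Assume that $A$ and $B$ are nuclear, and that $\kk$ sends the commutative square \eqref{eq:square} to a pushout square. Then $D$ is $KK$-equivalent to a nuclear $C^*$-algebra.
\end{theorem}

Let $\Gamma$ be a cocompact lattice in $Sp(n,1)$ with $n\ge 2$. It acts on the boundary sphere $S^{4n-1}$ of quaternionic hyperbolic space.

\begin{kor}\label{cor:Germain}
Germain's conjecture fails for $D=C^*_r(\Gamma)$ and $A=B=C(S^{4n-1})\rtimes_r\Gamma$.
\end{kor}

The proofs will be given in Section \ref{sec:square}. We do not decide Cuntz's weaker conjecture about $K$-groups.

\section{Nuclear bimodules and nuclear objects}

The first lemma collects standard facts, compare \cite{Sk88}. The essential part of an $(A,B)$-bimodule $E$ is the closure of $\pi(A)E$.

\begin{lem}\label{lem:bimod}\mbox{}
\begin{enumerate}
\item\label{b1} An invariant sub-bimodule of a $G$-nuclear bimodule is $G$-nuclear. A bimodule is $G$-nuclear if its essential part is.
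\item\label{b2} An interior tensor product is $G$-nuclear if one of its factors is.
\item\label{b3} If $\rho$ is a representation of $A$ on a Hilbert space $H$, then $(H\otimes B,\rho\otimes1)$ is a nuclear $(A,B)$-bimodule.
\item\label{b4} Let $\pi\colon A\to M(J)$ be an equivariant homomorphism which makes $J$ a $G$-nuclear $(A,J)$-bimodule. If $b$ is an invariant multiplier of $J$ with $b^*\pi(A)b\subseteq J$, then $b^*\pi(-)b\colon A\to J$ is $G$-nuclear.
\end{enumerate}
\end{lem}

\begin{proof}
The functor $-\rtimes G$ preserves sub-bimodules, essential parts and interior tensor products. So in the first two assertions we can assume that $G$ is trivial. It suffices to test nuclearity on vectors from a set which generates $E$ as a Hilbert module, since all other coefficient maps are obtained by compressions and limits.

The claim about sub-bimodules is clear. If $(u)$ is an approximate unit of $A$, then the coefficient maps of the vectors $\pi(u)\xi_i$ converge to that of the $\xi_i$. This shows Assertion \ref{b1}.

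Let $E$ be an $(A,B)$-bimodule and $E'$ be a $(B,C)$-bimodule. The coefficient map of the vectors $\xi_i\otimes\eta_i$ is the coefficient map of the $\xi_i$, followed by
\[
M_r(B)\to M_r(C)\,,\qquad (b_{ij})\mapsto(\langle\eta_i,b_{ij}\eta_j\rangle)\,.
\]
The latter is a compression of an amplification of the coefficient map of the $\eta_i$. This shows Assertion \ref{b2}. Assertion \ref{b3} holds since the coefficient maps of elementary tensors factorize over $M_r(\C)$.

For Assertion \ref{b4}, let $(d)$ be an approximate unit of $J\rtimes G$. The coefficient maps of the vectors $bd$ converge pointwise to $(b^*\pi(-)b)\rtimes G$.
\end{proof}

We call a morphism in $\KKG$ \emph{$G$-nuclear} if it is represented by a cycle with a $G$-nuclear bimodule. A Kasparov product is represented on the interior tensor product. Hence Lemma \ref{lem:bimod}.\ref{b2} has the following consequence.

\begin{kor}\label{cor:ideal}
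A composition is $G$-nuclear if one of its factors is. In particular, if $\kk^G(A)$ belongs to $\cN^G$, then $A$ is $K_G$-nuclear.
\end{kor}

We will recognize nuclear algebras by the following known criterion \cite{EL77}, \cite{CE77}.

\begin{lem}\label{lem:semi}
Let $R$ be a $C^*$-algebra such that $R\otimes_{\max}X\to R\otimes_{\max}X'$ is isometric for every inclusion $X\subseteq X'$ of $C^*$-algebras. Then $R$ is nuclear.
\end{lem}

\begin{proof}
Let $\pi$ be the universal representation of $R$ on $H$. We apply the assumption to $\pi(R)'\subseteq B(H)$. By \cite[Prop.~3.6.5]{BO08} there is a conditional expectation from $B(H)$ onto $\pi(R)'$. Thus $\pi(R)'$ is injective, and so is its commutant $R^{**}$. By \cite{CE77} the algebra $R$ is nuclear.
\end{proof}

Let $q\colon Y\to N$ be a surjective morphism of $G$-algebras.

\begin{lem}\label{lem:lift}
If $N$ is $G$-nuclear and $\ker(q)$ is equivariantly contractible, then $\kk^G(q)$ is an equivalence.
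\end{lem}

\begin{proof}
By the Choi--Effros theorem \cite{CE76}, the map $q\rtimes G$ has a cpc split $\sigma$. We make it equivariant by Haagerup's device for turning completely positive maps into multipliers. Let $u_g$ denote the canonical unitaries, $\mathbb{E}\colon Y\rtimes G\to Y$ the canonical expectation, and $e_{s,t}$ the matrix units of $K(\ell^2(G))$. We define
\[
\tilde\sigma\colon N\otimes K(\ell^2(G))\to Y\otimes K(\ell^2(G))\,,\qquad
b\otimes e_{s,t}\mapsto\mathbb{E}\big(u_s\,\sigma(u_s^*bu_t)\,u_t^*\big)\otimes e_{s,t}\,.
\]
With the unitary multiplier $W:=\sum_s u_s\otimes e_{s,s}$, this is the restriction of
\[
(\mathbb{E}\otimes\id)\circ\mathrm{Ad}(W)\circ(\sigma\otimes\id)\circ\mathrm{Ad}(W^*)\,,
\]
so it is cpc. It is a split of $q\otimes\id$. It is equivariant because $u_{gs}^*\,g(b)\,u_{gt}=u_s^*bu_t$ and $\mathbb{E}(u_gyu_g^*)=g(\mathbb{E}(y))$.

Hence $q\otimes\id$ is a semisplit surjection with contractible kernel, and $\kk^G(q\otimes\id)$ is an equivalence. By stability, so is $\kk^G(q)$.
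\end{proof}

\begin{prop}\label{prop:thick}
The subcategory $\cN^G$ is closed under shifts, fibres, countable coproducts and retracts.
\end{prop}

\begin{proof}
The class of $G$-nuclear algebras is closed under suspensions, countable sums, extensions and $-\otimes\mathbb{K}_G$. Together with Bott periodicity this settles shifts and coproducts.

Let $x\colon\kk^G(N)\to\kk^G(N')$ be a morphism, where $N$ and $N'$ are $G$-nuclear. By the extension picture of equivariant $KK$-theory (\cite{Th00}, see also \cite[Sec.~2.3]{MN06}), $x$ is up to stabilization the boundary map of an extension
\[
0\to SN'\otimes\mathbb{K}_G\to R\to N\otimes\mathbb{K}_G\to0
\]
with an equivariant cpc split. Then $R$ is $G$-nuclear, and $\kk^G(R)$ is the fibre of $x$. By shifting, $\cN^G$ is closed under cofibres as well.

Finally, let $X\xrightarrow{i}X'\xrightarrow{r}X$ be a retraction with $X'$ in $\cN^G$. The sequence $X\to X'\to X\to X'\to\cdots$ has two evident cofinal subsequences. They show that
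\[
X\simeq\mathrm{colim}\big(X'\xrightarrow{ir}X'\xrightarrow{ir}\cdots\big)\,.
\]
This colimit is the cofibre of an endomorphism of $\bigoplus_{\nat}X'$, so it belongs to $\cN^G$.
\end{proof}

\section{Deforming the identity into a nuclear map}

In this section we show that Assertion \ref{m1} of Theorem \ref{thm:main} implies Assertion \ref{m2}. We abbreviate $\hat A:=A\otimes\mathbb{K}_G$ and identify this algebra with $K(A\otimes\ell)$.

If $X$ is an adjointable operator between equivariant Hilbert modules, then
\[
X^\sharp:=\sum_{g\in G}g(X)\otimes e_{g,g}
\]
is a $G$-invariant operator between their tensor products with $\ell^2(G)$. This way of producing invariant operators is used in \cite{Me00}. We also write $X^\sharp$ for $(X\otimes1_{\ell^2(\nat)})^\sharp$.

\begin{construction}\label{con:pair}
Let $(E,\pi,F)$ be an equivariant Kasparov $(A,B)$-cycle in which $F$ is a selfadjoint contraction. Let $T\colon E_+\to E_-$ be the component of $F$. On the ungraded module $M:=E_+\oplus E_-$ we consider
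\[
\sigma_+:=\pi|_{E_+}\oplus0\,,\qquad \sigma_-:=0\oplus\pi|_{E_-}\,,\qquad
U:=\begin{pmatrix}(1-T^*T)^{1/2}&T^*\\T&-(1-TT^*)^{1/2}\end{pmatrix}.
\]
The operator $U$ is a selfadjoint unitary. We put $\hat M:=M\otimes\ell$ and define equivariant homomorphisms $\pi_\pm\colon\hat A\to L(\hat M)$ by
\[
\pi_+:=\sigma_+\otimes\id\,,\qquad\pi_-:=U^\sharp(\sigma_-\otimes\id)U^\sharp\,.
\]
\end{construction}

\begin{lem}\label{lem:pair}\mbox{}
\begin{enumerate}
\item\label{p1} The operator $\pi_+(a)-\pi_-(a)$ is compact for every $a$ in $\hat A$.
\item\label{p2} There are invariant positive contractions $e_k$ in $L(\hat M)$ such that for all $a$ in $\hat A$ and $y$ in $K(\hat M)$ we have
\[
e_k\pi_\pm(a)\in K(\hat M)\,,\qquad \|e_ky-y\|\to0\,,\qquad\|[e_k,\pi_\pm(a)]\|\to0\,.
\]
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to consider elements $a\otimes\kappa\otimes e_{g,h}$ with $a$ in $A$ and $\kappa$ in $K(\ell^2(\nat))$. The cycle conditions give, modulo compact operators,
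\[
g(U)\,\sigma_-(a)\,h(U)\equiv g(U)\begin{pmatrix}0&0\\ \pi(a)T&0\end{pmatrix}
\equiv\begin{pmatrix}T^*\pi(a)T&0\\0&0\end{pmatrix}\equiv\sigma_+(a)\,.
\]
This shows Assertion \ref{p1}.

By \cite[Lem.~1.4]{Ka88} the algebra $K(M)$ has an approximate unit $(d_k)$ of positive contractions which is quasicentral for $\sigma_+(A)$ and satisfies $\|g(d_k)-d_k\|\to0$ for every $g$. We put $e_k:=d_k^\sharp$. Since $(g(d_k))_k$ is an approximate unit for every $g$, we have $e_ky\to y$. The operator $g(d_k)\sigma_+(a)$ is compact, and $g(d_k)\sigma_+(a)-\sigma_+(a)h(d_k)$ tends to zero. This gives the two claims about $\pi_+$. Those about $\pi_-$ then follow from Assertion \ref{p1}.
\end{proof}

\begin{construction}\label{con:Psi}
For $0<i<k$ let $\chi_{k,i}$ be the function $r\mapsto\max(0,1-|kr-i|)$ on $[0,1]$. We choose a dense sequence $(a_l)$ in $\hat A$. After passing to a subsequence of $(e_k)$ we can assume that
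\begin{equation}\label{eq:comm}
\big\|[\chi_{k,i}(ce_k)^{1/2},\pi_\pm(a_l)]\big\|\le k^{-2}
\end{equation}
for all $0<i<k$, $l\le k$ and $c$ in $[0,1]$. To see this, approximate $\chi_{k,i}^{1/2}$ uniformly by polynomials and use Lemma \ref{lem:pair}.\ref{p2}.

For $t$ in $[0,3]$ let $c(t):=\min(t,1,3-t)$. Let $w(t)$ be $1$ on $[0,1]$, $2-t$ on $[1,2]$, and $0$ on $[2,3]$. We put
\[
h_{k,i}(t):=\chi_{k,i}(c(t)e_k)\,,\qquad \pi_t:=w(t)\pi_++(1-w(t))\pi_-
\]
and define $\Psi_k\colon S\hat A\to C_0((0,3),K(\hat M))$ by
\begin{equation}\label{eq:Psi}
\Psi_k(z)(t):=\sum_{i=1}^{k-1}h_{k,i}(t)^{1/2}\,\pi_t\big(z(i/k)\big)\,h_{k,i}(t)^{1/2}\,.
\end{equation}
Since $\chi_{k,i}(0)=0$, these operators are compact and vanish for $t=0$ and $t=3$. The map $\Psi_k$ is equivariant. It is cpc because $\pi_t$ is cpc and $\sum_ih_{k,i}(t)\le1$.
\end{construction}

Let $f$ be in $C_0((0,1))$ and $a$ be in $\hat A$.

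\begin{lem}\label{lem:Psi}\mbox{}
\begin{enumerate}
\item\label{s1} The difference $\Psi_k(f\otimes a)(t)-f(c(t)e_k)\,\pi_t(a)$ tends to zero, uniformly in $t$.
\item\label{s2} For all $z,z'$ in $S\hat A$ we have $\|\Psi_k(zz')-\Psi_k(z)\Psi_k(z')\|\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $f_k:=\sum_if(i/k)\chi_{k,i}$ is the piecewise linear interpolation of $f$. For $a=a_l$ and $k\ge l$, the estimate \eqref{eq:comm} bounds the difference in Assertion \ref{s1} by $k^{-1}\|f\|+\|f-f_k\|\,\|a\|$. The case of general $a$ follows by density.

For compact $y$ we have $f(e_k)y\to f(1)y=0$. Hence $f(e_k)(\pi_+(a)-\pi_-(a))$ tends to zero. Since $c=1$ on $[1,2]$, in Assertion \ref{s1} we can therefore replace $\pi_t$ by $\pi_+$ on all of $[0,2]$. On $[2,3]$ we have $\pi_t=\pi_-$. Moreover, $[f(ce_k),\pi_\pm(a)]$ tends to zero uniformly for $c$ in $[0,1]$. As $\pi_+$ and $\pi_-$ are homomorphisms, Assertion \ref{s2} follows for elementary tensors. It extends to all elements because the maps $\Psi_k$ are linear contractions.
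\end{proof}

\begin{prop}\label{prop:deform}
If $A$ is $K_G$-nuclear, then $S\hat A$ is $G$-nuclear up to homotopy.
\end{prop}

\begin{proof}
Let $B:=C([0,1],A)$. By assumption there is an equivariant $(A,B)$-cycle $(E,\pi,F)$ whose fibre at $0$ is $(A,\id,0)$ and whose fibre at $1$ has a $G$-nuclear bimodule. We can make $F$ a selfadjoint contraction without changing the bimodule \cite[Sec.~17.4]{Bl98}. We apply the Constructions \ref{con:pair} and \ref{con:Psi}, and we indicate fibres over points of $[0,1]$ by superscripts.

\emph{The fibre at $0$.} Here $\hat M^0=A\otimes\ell$, $\pi_+^0=\id_{\hat A}$ and $\pi_-^0=0$. By Lemma \ref{lem:Psi}.\ref{s1}, the element $\Psi^0_k(f\otimes a)(t)$ converges uniformly to $f(c(t))w(t)a$. This is $f(t)a$ for $t\le1$ and zero for $t\ge1$. Thus $\Psi_k^0$ converges pointwise to the extension by zero
\[
\iota\colon C_0((0,1),\hat A)\to C_0((0,3),\hat A)\,.
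\]

\emph{The fibre at $1$.} The essential part of the $(\hat A,A)$-bimodule $(\hat M^1,\pi^1_\pm)$ is isomorphic to $(A\otimes\ell)\otimes_AE^1_\pm$. By Lemma \ref{lem:bimod} the bimodule $(\hat M^1,\pi^1_\pm)$ is therefore $G$-nuclear. We put $J:=C_0((0,3),K(\hat M^1))$. Then
\[
J\cong\hat M^1\otimes_AC_0\big((0,3),K(\hat M^1,A)\big)
\]
is a $G$-nuclear $(\hat A,J)$-bimodule for either of the actions $\pi_\pm^1$. By \eqref{eq:Psi}, the map $\Psi^1_k$ is a finite sum of maps $z\mapsto b^*\pi^1_\pm(z(i/k))b$. Here $b$ is one of the invariant multipliers $(wh^1_{k,i})^{1/2}$ and $((1-w)h^1_{k,i})^{1/2}$ of $J$. By Lemma \ref{lem:bimod}.\ref{b4} the map $\Psi^1_k$ is $G$-nuclear.

\emph{Returning to $S\hat A$.} Kasparov's stabilization theorem provides an adjointable isometry $v\colon M\otimes\ell^2(\nat)\to B\otimes\ell^2(\nat)$, which need not be equivariant. Conjugation by $v^\sharp$ is an equivariant homomorphism $K(\hat M)\to C([0,1],\hat A)$. We compose $\Psi_k$ with it and rescale $(0,3)$ to $(0,1)$. This gives an asymptotically multiplicative sequence of equivariant cpc maps
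\[
\Theta_k\colon S\hat A\to C([0,1],S\hat A)\,.
\]
Each $\ev_1\circ\Theta_k$ is $G$-nuclear. The maps $\ev_0\circ\Theta_k$ converge pointwise to the homomorphism $\theta$ given by
\[
\theta(z)(t)=(v^0)^\sharp\,\iota(z)(3t)\,((v^0)^\sharp)^*\,.
\]

The isometry $v^0$ is connected with the identity of $A\otimes\ell^2(\nat)$ by a strongly continuous path of adjointable isometries \cite[Sec.~1.3]{JT91}. We apply $\sharp$ to this path and replace the factor $3$ by a parameter running through $[1,3]$. This shows that $\theta$ is homotopic to the identity through equivariant homomorphisms.

Let $\Phi_k$ be the concatenation of three paths: the homotopy from $\id$ to $\theta$, the straight line from $\theta$ to $\ev_0\circ\Theta_k$, and $\Theta_k$. The straight lines consist of equivariant cpc maps and converge pointwise to the constant path at $\theta$. Hence $(\Phi_k)$ is asymptotically multiplicative. Since these maps are contractions, the convergence is uniform on compact sets. So $\Phi_k$ satisfies the conditions of Definition \ref{def:hn} for large $k$.
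\end{proof}

\section{The nuclear model}\label{sec:model}

Until the final proof of this section, $A$ denotes a $G$-algebra which is $G$-nuclear up to homotopy.

\begin{construction}\label{con:N}
Let $(a_l)_{l\ge0}$ be a dense sequence in $A$. We choose compact subsets $F_n$ of $A$ and maps $\Phi_n$ inductively, starting with $F_0:=\{a_0\}$. Given $F_n$, let $\Phi_n$ be as in Definition \ref{def:hn} for $F_n$ and $\epsilon=2^{-n}$. We write
\[
\varphi_n:=\ev_1\circ\Phi_n\,,\qquad\varphi_{m,n}:=\varphi_{m-1}\circ\dots\circ\varphi_n\,,\qquad\varphi_{n,n}:=\id_A\,,
\]
and put
\begin{equation}\label{eq:F}
F_{n+1}:=\{\Phi_n(a)(s)\mid a\in F_n,\ s\in[0,1]\}\cup\{\varphi_{n+1,m}(a_l)\mid m,l\le n+1\}\,.
\end{equation}
These sets increase, and their union is dense in $A$.

For $\tau$ in $[0,\infty)$ we define an equivariant cpc map $\Lambda_\tau\colon A\to C_b([0,\infty),A)$. Write $\tau=n+s$ with $n$ a non-negative integer and $s$ in $[0,1]$, and put $a':=\Phi_n(a)(1-s)$. Then
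\[
\Lambda_\tau(a)(u):=\begin{cases}
a&u\le n\,,\\
\Phi_n(a)\big((1-s)(u-n)\big)&n\le u\le n+1\,,\\
\Phi_m\big(\varphi_{m,n+1}(a')\big)(u-m)&m\le u\le m+1\,,\ m\ge n+1\,.
\end{cases}
\]
The two descriptions of $\Lambda_\tau$ at an integer $\tau$ agree. Since all maps involved are contractions, $\tau\mapsto\Lambda_\tau(a)$ is norm continuous. Note that
\begin{equation}\label{eq:start}
\Lambda_\tau(a)(0)=a\qquad\text{for all }\tau\,.
\end{equation}

Let $q$ be the projection onto $C_b([0,\infty),A)/C_0([0,\infty),A)$, and put $\lambda_n:=q\circ\Lambda_n$. By construction
\begin{equation}\label{eq:lambda}
q(\Lambda_{n+s}(a))=\lambda_{n+1}\big(\Phi_n(a)(1-s)\big)\,,\qquad\text{in particular}\quad\lambda_n=\lambda_{n+1}\circ\varphi_n\,.
\end{equation}
So the invariant selfadjoint subspaces $\lambda_n(A)$ increase. We define
\[
N:=\overline{\textstyle\bigcup_n\lambda_n(A)}\,,\qquad Y:=q^{-1}(N)\,.
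\]
By \eqref{eq:lambda}, every $\Lambda_\tau$ takes values in $Y$.
\end{construction}

\begin{lem}\label{lem:mult}\mbox{}
\begin{enumerate}
\item\label{n1} For all $a,b$ in $A$ we have $\lim_{\tau\to\infty}\|\Lambda_\tau(ab)-\Lambda_\tau(a)\Lambda_\tau(b)\|=0$.
\item\label{n2} $N$ and $Y$ are $G$-algebras.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a,b$ be in $F_n$ and $\tau$ be in $[n,n+1]$. For $u$ in $[m,m+1]$ with $m\ge n$, the map $\Lambda_\tau(-)(u)$ is a composition of maps $\ev_{s_j}\circ\Phi_j$ for $j=n,\dots,m$. By \eqref{eq:F}, the images of $a$ and $b$ lie in $F_j$ when the factor with index $j$ is applied. This factor does not enlarge the previous defect of multiplicativity, and it adds at most $2^{-j}$. Hence
\begin{equation}\label{eq:defect}
\|\Lambda_\tau(ab)-\Lambda_\tau(a)\Lambda_\tau(b)\|\le2^{1-n}\,.
\end{equation}
Assertion \ref{n1} follows by density.

For $m\ge\max(n,k,l)$ the elements $a:=\varphi_{m,n}(a_k)$ and $b:=\varphi_{m,n}(a_l)$ lie in $F_m$. By \eqref{eq:defect}, the product $\lambda_n(a_k)\lambda_n(a_l)=\lambda_m(a)\lambda_m(b)$ has distance at most $2^{1-m}$ from $\lambda_m(ab)$. Since $m$ is arbitrary, this product belongs to $N$. Thus $N$ is a $C^*$-algebra. It is separable and invariant, and hence so is $Y$.
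\end{proof}

\begin{prop}\label{prop:Nnuc}
The $G$-algebra $N$ is $G$-nuclear.
\end{prop}

\begin{proof}
Let $X$ be any $C^*$-algebra, not necessarily separable. We write $\odot$ and $\rtimes_{\mathrm{alg}}$ for the algebraic tensor product and crossed product. For $z_n$ in $(A\rtimes_{\mathrm{alg}}G)\odot X$ and $m\ge n$ we put
\[
z_m:=((\varphi_{m,n}\rtimes G)\otimes\id)(z_n)\,,\qquad z:=((\lambda_m\rtimes G)\otimes\id)(z_m)\,.
\]
By \eqref{eq:lambda} the element $z$ does not depend on $m$. As $n$ and $z_n$ vary, these elements form a dense subspace of $(N\rtimes G)\otimes_{\max}X$. We claim that
\begin{equation}\label{eq:norm}
\|z\|_{(N\rtimes G)\otimes_{\max}X}=\lim_{m\to\infty}\|z_m\|_{(A\rtimes G)\otimes_{\min}X}\,.
\end{equation}

The cpc map $\lambda_m\rtimes G=(\lambda_{m+1}\rtimes G)\circ(\varphi_m\rtimes G)$ is nuclear. It therefore induces a contraction from the minimal to the maximal tensor product with $X$. So $\|z\|_{\max}\le\|z_m\|_{\min}$ for every $m$.

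For the other inequality we restrict functions on $[0,\infty)$ to the integers. This is an equivariant homomorphism $N\to\prod_mA/\bigoplus_mA$ which sends $\lambda_n(a)$ to the class of $(\varphi_{m,n}(a))_{m\ge n}$. It induces a $*$-homomorphism
\[
(N\rtimes_{\mathrm{alg}}G)\odot X\to\prod_m\big((A\rtimes G)\otimes_{\min}X\big)\Big/\bigoplus_m\big((A\rtimes G)\otimes_{\min}X\big)
\]
which sends $z$ to the class of $(z_m)_m$. Every $*$-homomorphism from this domain to a $C^*$-algebra is contractive for the maximal norm. Hence $\limsup_m\|z_m\|_{\min}\le\|z\|_{\max}$, and \eqref{eq:norm} follows.

The right-hand side of \eqref{eq:norm} does not change if we replace $X$ by a larger $C^*$-algebra. Therefore $(N\rtimes G)\otimes_{\max}-$ preserves isometric inclusions. By Lemma \ref{lem:semi} the algebra $N\rtimes G$ is nuclear.
\end{proof}

\begin{prop}\label{prop:retract}
The object $\kk^G(A)$ is a retract of $\kk^G(N)$.
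\end{prop}

\begin{proof}
The kernel of $q\colon Y\to N$ is the equivariantly contractible algebra $C_0([0,\infty),A)$. By Proposition \ref{prop:Nnuc} and Lemma \ref{lem:lift}, the morphism $\kk^G(q)$ is an equivalence. It remains to exhibit $\kk^G(A)$ as a retract of $\kk^G(Y)$.

By Lemma \ref{lem:mult}.\ref{n1},
\[
Z:=\Big\{(a,f)\in A\oplus C_b([0,\infty),Y)\ \Big|\ \lim_{\tau\to\infty}\|f(\tau)-\Lambda_\tau(a)\|=0\Big\}
\]
is a $G$-algebra. We consider the equivariant homomorphisms
\[
A\xleftarrow{\ p\ }Z\xrightarrow{\ i\ }Y\xrightarrow{\ r\ }A\,,\qquad p(a,f):=a\,,\quad i(a,f):=f(0)\,,\quad r(y):=y(0)\,.
\]
The map $p$ has the equivariant cpc split $a\mapsto(a,\tau\mapsto\Lambda_\tau(a))$ and the contractible kernel $C_0([0,\infty),Y)$. Hence $\kk^G(p)$ is an equivalence.

By \eqref{eq:start} we have $\lim_{\tau\to\infty}r(f(\tau))=a$ for every $(a,f)$ in $Z$. So the homomorphisms $(a,f)\mapsto r(f(\tau))$ extend to a homotopy over $[0,\infty]$ from $r\circ i$ to $p$. Consequently
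\[
\kk^G(r)\circ\big(\kk^G(i)\circ\kk^G(p)^{-1}\big)\simeq\id_{\kk^G(A)}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A$ now be any $G$-algebra. Assertion \ref{m1} implies Assertion \ref{m2} by Proposition \ref{prop:deform}.

Assume Assertion \ref{m2}. By the Propositions \ref{prop:Nnuc} and \ref{prop:retract}, the object $\kk^G(S\hat A)\simeq\Sigma^{-1}\kk^G(A)$ is a retract of an object of $\cN^G$. Proposition \ref{prop:thick} then gives Assertion \ref{m3}.

By \cite[Thm.~6.1]{OS21}, every amenable action on a separable nuclear $C^*$-algebra is $KK^G$-equivalent to an amenable action on a Kirchberg algebra. So Assertion \ref{m3} implies Assertion \ref{m4}. Finally, Assertion \ref{m4} implies Assertion \ref{m1} by Corollary \ref{cor:ideal}.
\end{proof}

\section{$K$-amenability and duality}\label{sec:cor}

Recall from \cite{Cu83}, \cite{JV84} that $G$ is $K$-amenable if the identity in $KK^G(\C,\C)$ is represented on a $G$-Hilbert space which is weakly contained in the regular representation. Equivalently, $C^*(G)\to C^*_r(G)$ is a $KK$-equivalence.

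\begin{proof}[Proof of Corollary \ref{cor:Kam}]
For a $G$-Hilbert space $H$ the bimodule $H\rtimes G$ is $H\otimes C^*(G)$ with the diagonal left action of $G$. It is generated by the vectors $\xi\otimes1$, whose coefficient maps are given by
\[
u_g\mapsto\big(\langle\xi_i,g\xi_j\rangle\,u_g\big)_{i,j}\,.
\]
If $H$ is a multiple of $\ell^2(G)$, then this bimodule is nuclear by Fell absorption and Lemma \ref{lem:bimod}.\ref{b3}. If $H$ is weakly contained in $\ell^2(G)$, then the displayed maps are point-norm limits of such maps for multiples of $\ell^2(G)$. So $H$ is again $G$-nuclear. Thus Assertion \ref{k1} implies that $\C$ is $K_G$-nuclear, and Theorem \ref{thm:main} gives Assertion \ref{k2}.

Now assume that $\kk^G(\C)\simeq\kk^G(N)$ with $N$ $G$-nuclear. If $A$ is a nuclear $G$-algebra, then $\kk^G(A)\simeq\kk^G(A\otimes N)$. The algebra $A\otimes N$ is nuclear, and the diagonal action on it is amenable. So Theorem \ref{thm:main} gives Assertion \ref{k3}. Conversely, Assertion \ref{k2} is a special case of Assertion \ref{k3}.

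Finally, the map from the maximal to the reduced crossed product is natural on the Kasparov category. It is an isomorphism for $N$, and hence a $KK$-equivalence for $\C$. So Assertion \ref{k2} implies Assertion \ref{k1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dual}]
Let $\otimes$ be the tensor product in question, and let $X$ represent the dual of $A$. There are classes $\eta$ in $KK(\C,A\otimes X)$ and $\varepsilon$ in $KK(X\otimes A,\C)$ with
\[
\id_A=(\id_A\otimes\varepsilon)\circ(\eta\otimes\id_A)\,.
\]
We represent $\eta$ on a countably generated Hilbert $(A\otimes X)$-module $E$. We represent $\varepsilon$ by an essential cycle \cite[Prop.~18.3.6]{Bl98}, so that its Hilbert space $H$ carries commuting representations $\rho_X$ of $X$ and $\rho_A$ of $A$. Then $\id_A$ is represented on the bimodule
\[
E\otimes_{A\otimes X}(A\otimes H)\,,
\]
where $A$ acts from the left through $\rho_A$.

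By the stabilization theorem, $E$ is a summand of $\ell^2(\nat)\otimes(A\otimes X)$. So the displayed bimodule is a sub-bimodule of $(\ell^2(\nat)\otimes H)\otimes A$ with the left action $1\otimes\rho_A\otimes1$. It is nuclear by Lemma \ref{lem:bimod}. Hence $A$ is $K$-nuclear, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Pushout squares}\label{sec:square}

We consider the square \eqref{eq:square} and omit its four homomorphisms from the notation. Let
\[
C:=\big\{(f,d,f')\in C_0((-1,0],A)\oplus D\oplus C_0([0,1),B)\ \big|\ f(0)=d\text{ in }A,\ f'(0)=d\text{ in }B\big\}
\]
be the mapping cone of $D\to A\oplus B$. Germain's homomorphism is
\begin{equation}\label{eq:j}
j\colon C\to C_0((-1,1),P)\,,\qquad j(f,d,f')(t):=\begin{cases}f(t)&t\le0\,,\\f'(t)&t\ge0\,.\end{cases}
\end{equation}
We have a fibre sequence
\begin{equation}\label{eq:fibre}
\kk(C)\to\kk(D)\to\kk(A)\oplus\kk(B)\,.
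\end{equation}
It identifies $\Sigma\kk(C)$ with the pushout of $\kk(A)\leftarrow\kk(D)\to\kk(B)$, naturally in the span $A\leftarrow D\to B$. For the constant span at $P$ the mapping cone is $C_0((-1,1),P)$, and $j$ is induced by the map of spans. Thus $\kk$ sends \eqref{eq:square} to a pushout square if and only if $\kk(j)$ is an equivalence.

\begin{lem}\label{lem:j}
If $A$ and $B$ are nuclear, then $j$ is a nuclear map.
\end{lem}

\begin{proof}
For $\delta$ in $(0,1)$ we choose a continuous function $\chi_\delta\colon[-1,1]\to[0,1]$ which is $1$ on $[-1,-\delta]$ and $0$ on $[\delta,1]$. We define $j_\delta\colon C\to C_0((-1,1),P)$ by
\[
j_\delta(f,d,f')(t):=\chi_\delta(t)\,f(\min(t,0))+(1-\chi_\delta(t))\,f'(\max(t,0))\,.
\]
The two summands factorize by completely positive maps over the nuclear algebras $C_0((-1,1),A)$ and $C_0((-1,1),B)$. Hence $j_\delta$ is nuclear. Since $f(0)=f'(0)$ in $P$, the maps $j_\delta$ converge pointwise to $j$ as $\delta\to0$.
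\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:square}]
By Lemma \ref{lem:j} the bimodule defined by $j$ is nuclear. By assumption $\kk(j)$ is an equivalence, so the identity of $\kk(C)$ factorizes over it. Corollary \ref{cor:ideal} shows that $C$ is $K$-nuclear. By Theorem \ref{thm:A} the object $\kk(C)$ belongs to $\cN$. In view of \eqref{eq:fibre} and Proposition \ref{prop:thick}, so does $\kk(D)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Germain}]
The sphere $S^{4n-1}$ is the quotient of $Sp(n,1)$ by a minimal parabolic subgroup, which is amenable. So $\Gamma$ acts amenably on it. Therefore $C(S^{4n-1})\rtimes_r\Gamma$ is nuclear \cite{AD87}, and it contains $C^*_r(\Gamma)$ as a unital subalgebra. If Germain's conjecture held for this amalgamated free product, then by Theorem \ref{thm:square} the algebra $C^*_r(\Gamma)$ would be $KK$-equivalent to a nuclear one. This contradicts Skandalis's theorem \cite{Sk88}.
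\end{proof}

\end{document}
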